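\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}[1]{{\bf 1}_{#1}}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newcommand{\proof}{\noindent{\em Proof}.\/ }
\newcommand{\qed}{~\hfill$\Box$\medskip}

\newtheorem{theorem}{\indent\sc Theorem}
\newtheorem{lemma}{\indent\sc Lemma}
\newtheorem{prop}{\indent\sc Proposition}

\begin{document}

\title{Maximal function of simple random walk and failure of the ergodic
theorem in $L^1$ for solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
Abstract
\end{center}
\begin{scriptsize}
We give a solvable group on which the maximal functions of simple random walk
and of the heat semigroup are not of weak type $(1,1)$, for any finite
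generating set. In every free action of the group the random walk averages of
some integrable function diverge almost everywhere. We also find the exact
order of growth of the weak type constant.
\end{scriptsize}

\footnotetext{2020 {\it MS Classification}: Primary 37A30, 60B15; Secondary
42B25, 43A07.}

\section{Main results and background}\label{s:main}

Let $G$ be a finitely generated group and let $\mu$ be a symmetric probability
measure whose support is finite and generates $G$. The basic example is the step
distribution of simple random walk on a Cayley graph. For a measure preserving
right action of $G$ on a space $(X,m)$ we let
$$
Pf(x)=\sum_{g\in G}\mu(g)f(xg)\,,\qquad
M_Nf=\max_{0\leq n\leq N}P^n|f|\,,\qquad Mf=\sup_{n\geq 0}P^n|f|\,.
$$
In particular we may take $X=G$ with the counting measure, and we denote by $W_N$
the least constant such that
\begin{equation}\label{e:W}
\#\{x\in G:\; M_Nf(x)>\lambda\}\leq \frac{W_N}{\lambda}\|f\|_1\,,\quad
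f\in\ell^1(G)\,,\;\lambda>0\,.
\end{equation}
If $m$ is a probability measure and $f\in L\log L$, then $Mf<\infty$ and
$P^{2n}f$ converges almost everywhere (\cite{Ro}, see also \cite{St,Os}).
Two questions remain at the endpoint. Is $f\in L^1$ enough when $G$ is amenable?
Is $M$, or at least the maximal operator of the heat semigroup $e^{t(P-I)}$, of
weak type $(1,1)$ on every Cayley graph? We answer both in the negative.

We say that {\rm (H)} holds if $G$ maps homomorphically onto a wreath product
$\Z\wr\Gamma$ and the image of $\mu$ in $\Gamma$ has positive asymptotic entropy
(the terms are explained in Section~\ref{s:prel}). For the lamplighter group
$\Gamma=\Z_2\wr\Z^3$ the entropy is always positive \cite{KV}. Hence {\rm (H)}
holds for every $\mu$ on
$$
G=\Z\wr(\Z_2\wr\Z^3)\,,
$$
which is solvable of derived length three. It also holds for every $\mu$ on a free
solvable group of rank at least five and derived length at least three.

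\begin{theorem}\label{t:weak}
Under {\rm (H)} the following are equivalent:
\begin{enumerate}
\item[\rm (i)] $M$ is of weak type $(1,1)$ on $G$;
\item[\rm (ii)] $f\mapsto\sup_{t>0}e^{t(P-I)}|f|$ is of weak type $(1,1)$ on $G$;
\item[\rm (iii)] $G$ is not amenable.
\end{enumerate}
\end{theorem}
The bound $W_N\leq C\log N$ is valid on every group, see Lemma~\ref{l:upper}. In
the above examples the failure is therefore as strong as it can be.
\begin{theorem}\label{t:log}
If $G$ is amenable and maps onto $\Z\wr(\Z_2\wr\Z^3)$, then for every $\mu$
$$
c\log N\leq W_N\leq C\log N\,,\quad N\geq 2\,.
$$
\end{theorem}
Here is the consequence for the pointwise ergodic theorem.
\begin{theorem}\label{t:div}
Let $G$ be amenable and assume {\rm (H)}. For every free measure preserving action
of $G$ on a standard probability space there is $0\leq f\in L^1$ such that
\begin{equation}\label{e:div}
\limsup_{n\to\infty}P^nf=\infty\quad\mbox{almost everywhere.}
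\end{equation}
If $\Gamma=\Z_2\wr\Z^3$ and $\Phi\geq 1$ is nondecreasing with
$\Phi(t)=o(\log\log t)$ as $t\to\infty$, then in some ergodic action {\rm(\ref{e:div})}
holds for a function $f\geq 0$ with $f\Phi(f)\in L^1$.
\end{theorem}

The $L^1$ theory of convolution powers has been developed mostly for abelian
groups. On $\Z$ the weak type inequality is known for symmetric unimodal measures
\cite{BJR} and for centered measures with finite variance \cite{BC}. More
results and questions are in \cite{Cu,CL}, and for general groups in
\cite{JRT,Ne}. On groups of polynomial growth $\sup_N W_N<\infty$, because the
Gaussian estimates of \cite{HS} bound $M$ by the Hardy--Littlewood maximal
operator. Positive results for heat semigroups on certain solvable Lie groups of
exponential growth are given in \cite{CGGM}, and the dependence of the Euclidean
constant on the dimension is studied in \cite{SS,WYZ}. On every amenable group the
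averages over tempered F{\o}lner sets converge almost everywhere for $f\in L^1$
\cite{Li}. By Theorem~\ref{t:div} the random walk averages behave differently.

The closest earlier results are two counterexamples. Ornstein \cite{Or}
constructed a self-adjoint positive contraction whose powers diverge on an
integrable function, and Tao \cite{Ta} adapted the construction to spherical
averages in an action of the free group. We borrow their main idea: portions of
mass wait on a set of very small measure and are released at prescribed times, so
that each portion is reinforced by what remains of the earlier ones. In those
examples the underlying graph can be designed freely. We have to work with one
amenable group and a given finitely supported measure. We obtain the waiting
times from the entropy of the walk on $\Gamma$, by an argument akin to Shannon's
random coding. The lamps of $\Z\wr\Gamma$ drive a diffusion on a circle, which is
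switched off while the mass is waiting, see Lemma~\ref{l:release}.

Section~\ref{s:prel} contains notation and the classical results which we use.
In Section~\ref{s:est} we estimate the lamp configuration and the entropy of the
walk. The upper bounds, which are the easy part of Theorems~\ref{t:weak} and
\ref{t:log}, are in Section~\ref{s:suf}. In Section~\ref{s:nec} we construct the
counterexample, prove the three theorems and indicate what is left open.

\section{Preliminaries}\label{s:prel}

Let $\Gamma$ be a finitely generated group with identity $e$. We write
$\langle\cdot,\cdot\rangle$ for the pairing $\sum_x u(x)v(x)$ and $\|\cdot\|$ for
the $\ell^2$ norm. For $\gamma\in\Gamma$ and a function $\ell$ on $\Gamma$ we put
$(\gamma\ell)(x)=\ell(\gamma^{-1}x)$. The group $\Z\wr\Gamma$ consists of the pairs
$(\ell,\gamma)$, where $\ell:\Gamma\to\Z$ has finite support, with the product
$$
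(\ell,\gamma)(\ell',\gamma')=(\ell+\gamma\ell',\gamma\gamma')\,.
$$
We call $\ell$ the {\it lamp configuration} and $\gamma$ the {\it position}. The group
$\Z_2\wr\Z^3$ is defined in the same way.

Assume {\rm (H)}. Let $g_i=(\beta_i,y_i)$, $i\geq 1$, be independent elements of
$\Z\wr\Gamma$ distributed according to the image of $\mu$, and let
$$
X_n=g_1\cdots g_n=(\ell_n,Y_n)\,,\quad\mbox{so that}\quad
\ell_n=\sum_{i=1}^nY_{i-1}\beta_i\,.
$$
The symbols $\PP$ and $\E$ refer to this walk. We fix a finite set $B\subset\Gamma$
which contains the supports of all possible values of $\beta_1$. Let $\nu$ be the law
of $y_1$, let $\nu^n$ be its $n$-fold convolution, and let
$$
I_n=-\log\nu^n(Y_n)\,,\qquad H_n=\E I_n\,.
$$
The {\it asymptotic entropy} is $h=\lim H_n/n=\inf H_n/n$. By the Shannon theorem
for random walks \cite{De,KV},
\begin{equation}\label{e:shannon}
\E|I_n-hn|=o(n)\,.
\end{equation}
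Since $h>0$, the walk $Y_n$ has nontrivial Poisson boundary \cite{KV}, and so it is
transient. Let $q_n=\max_\gamma\nu^n(\gamma)$. By symmetry and the Cauchy--Schwarz
inequality $q_{2n+1}\leq q_{2n}=\nu^{2n}(e)$, therefore
\begin{equation}\label{e:q}
\sum_{n=0}^\infty q_n<\infty\,.
\end{equation}

We will use three more classical results. Stein's maximal theorem \cite{St},
applied to $P^2$, gives $\|M\psi\|\leq C\|\psi\|$ for $\psi\in\ell^2(G)$, with an
absolute constant $C$. Kesten's theorem \cite{Ke} says that the norm of $P$ on
$\ell^2(G)$ is less than $1$ if $G$ is not amenable. By Nikishin's theorem
\cite[Chapter~VI]{GR}, if $m$ is a probability measure and $Mf<\infty$ a.e.\ for every
$f\in L^1(m)$, then there are a set $X_0$ with $m(X_0)\geq 3/4$ and a number
$C_0<\infty$ such that
\begin{equation}\label{e:nik}
m(X_0\cap\{Mf>1\})\leq C_0\|f\|_1\,,\quad f\in L^1(m)\,.
\end{equation}

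To deal with discrete and continuous time at once we define
$$
Q_k=e^{-k}\sum_{n=0}^{2k}\frac{k^n}{n!}P^n\,,\qquad R_Nf=\max_{1\leq k\leq N}Q_k|f|\,.
$$
Clearly,
\begin{equation}\label{e:R}
R_Nf\leq M_{2N}f\quad\mbox{and}\quad R_Nf\leq\sup_{t>0}e^{t(P-I)}|f|\leq Mf\,.
\end{equation}
The next lemma is Calder\'on's transference principle \cite{Ca}.

\begin{lemma}\label{l:transfer}
Let $G$ be amenable. If $R_N$ is of weak type $(1,1)$ on $G$ with constant $W$, then
it is of weak type $(1,1)$ with constant $2W$ in every probability preserving action.
\end{lemma}
\proof
Let $S=\bigcup_{n\leq 2N}\supp\mu^n$. Choose a finite nonempty set $F\subset G$
with $|FS|\leq 2|F|$. For $x\in X$ let $f_x(g)=f(xg)\ind{FS}(g)$. Then
$R_Nf_x(g)=R_Nf(xg)$ for $g\in F$. We apply the assumption to $f_x$ and integrate in
$x$, to get $\lambda|F|\,m(R_Nf>\lambda)\leq W|FS|\,\|f\|_1$.
\qed

The letters $c$ and $C$ stand for positive numbers which may change from line to
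line. They depend only on $G$, $\mu$ and the homomorphism in {\rm (H)}.

\section{Estimates of lamp configuration and entropy}\label{s:est}

Throughout this section we assume {\rm (H)}. The function $Y_{i-1}\beta_i$ is bounded
by a constant and supported in $Y_{i-1}B$. Thus for $i\leq j$
\begin{equation}\label{e:pair}
\big\langle |Y_{i-1}\beta_i|,|Y_{j-1}\beta_j|\big\rangle\leq
C\,\ind{BB^{-1}}(Y_{i-1}^{-1}Y_{j-1})\,.
\end{equation}
The right-hand side is independent of $Y_{i-1}$ and its mean is at most $Cq_{j-i}$.

\begin{lemma}\label{l:mask}
For every $A\subset\Gamma$ and $n\geq 0$,
$$
\E\|\ell_n\ind{\Gamma\setminus AB}\|^2\leq C\sum_{i=0}^{n-1}\PP(Y_i\notin A)\,.
$$
In particular $\E\|\ell_n\|^2\leq Cn$.
\end{lemma}
\proof
Outside $AB$ we have $|\ell_n|\leq\sum_{i\leq n}\ind{\{Y_{i-1}\notin A\}}|Y_{i-1}\beta_i|$.
We expand the square of the norm and in each term keep only the indicator with the
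smaller index. By (\ref{e:pair}) the expectation is at most
$C\sum_{i\leq j\leq n}\PP(Y_{i-1}\notin A)\,q_{j-i}$, and we use (\ref{e:q}). For the last
assertion take $A=\emptyset$.
\qed

Let $\ell_n'$ be an independent copy of $\ell_n$. We need the following law of large
numbers (for general cocycles compare \cite{EO}).

\begin{lemma}\label{l:lln}
There is $\sigma>0$ such that for all integers $n,r\geq 1$,
$$
\E\big|\,\|\ell_n\|^2-\sigma^2n\big|+\E|\langle\ell_n,\ell_n'\rangle|
\leq C\Big(r^2\sqrt n+n\sum_{k\geq r}q_k\Big)\,.
$$
\end{lemma}
\proof
For $i\leq j$ let $\kappa_{i,j}=\langle Y_{i-1}\beta_i,Y_{j-1}\beta_j\rangle
=\langle\beta_i,y_i\cdots y_{j-1}\beta_j\rangle$. This is a bounded function of
$g_i,\ldots,g_j$, and $\E|\kappa_{i,j}|\leq Cq_{j-i}$. Put
$$
\sigma^2=\E\kappa_{1,1}+2\sum_{k\geq 1}\E\kappa_{1,1+k}\,,\qquad
\zeta_i=\kappa_{i,i}+2\sum_{0<k<r}\kappa_{i,i+k}\,.
$$
Then $|\E\zeta_i-\sigma^2|\leq C\sum_{k\geq r}q_k$, and the $L^1$ distance between
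$\|\ell_n\|^2$ and $\sum_{i\leq n}\zeta_i$ is at most $C(r^2+n\sum_{k\geq r}q_k)$. Since
$|\zeta_i|\leq Cr$, and $\zeta_i$, $\zeta_j$ are independent for $|i-j|\geq r$, the variance of
$\sum_{i\leq n}\zeta_i$ is at most $Cr^3n$. This bounds the first term. By the symmetry of
$\nu$ the element $Y_i^{-1}Y_j'$ has the law $\nu^{i+j}$, hence
$$
\E|\langle\ell_n,\ell_n'\rangle|\leq C\sum_{0\leq i,j<n}q_{i+j}\leq
C\Big(r^2+n\sum_{k\geq r}q_k\Big)\,.
$$

We now know that $\sigma^2=\lim\E\|\ell_n\|^2/n$, and we check that the limit is positive.
Let $u=(\ind{\{e\}},e)$. There is $s\geq 1$ such that
$p=\PP(X_s=u)=\PP(X_s=u^{-1})>0$. We cut the first $ks$ steps into $k$ blocks of length $s$.
We condition on the set of blocks whose product is $u$ or $u^{-1}$, and on the products of
all the other blocks. Then $\ell_{ks}$ is a fixed vector plus a sum of fixed unit vectors
with independent symmetric signs, one for each block of the first kind. Therefore
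$\E\|\ell_{ks}\|^2\geq 2pk$.
\qed

All the errors in our construction will be measured by
\begin{equation}\label{e:delta}
\delta_T=T^{-1/2}+\frac1T\max_{0\leq n\leq 2T}\Big(\E|I_n-hn|+
\E\big|\,\|\ell_n\|^2-\sigma^2n\big|+\E|\langle\ell_n,\ell_n'\rangle|\Big)\,,
\end{equation}
where $T=1,2,\ldots$.

\begin{lemma}\label{l:delta}
$\delta_T\to 0$ as $T\to\infty$. If $\Gamma=\Z_2\wr\Z^3$, then $\delta_T\leq CT^{-1/10}$.
\end{lemma}
\proof
The first assertion follows from (\ref{e:shannon}), (\ref{e:q}) and Lemma~\ref{l:lln} with
$r=\lceil T^{1/5}\rceil$.

Let $\Gamma=\Z_2\wr\Z^3$ and let $S_n\in\Z^3$ be the position of $Y_n$. This is a genuinely
three-dimensional random walk, so $q_n\leq\max_x\PP(S_n=x)\leq Cn^{-3/2}$, see
\cite[\S7]{Sp}. By Lemma~\ref{l:lln} with the same $r$, the last two expectations in
(\ref{e:delta}) are at most $CT^{9/10}$. It remains to estimate $\E|I_n-hn|$.

We first bound the conditional entropy $H(Y_n\,|\,Y_{2n})=2H_n-H_{2n}$ by revealing a coarse
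trajectory, a device taken from \cite{FS}. Let $n$ and $r$ be powers of $2$ with
$r\leq n^{1/6}<2r$. We cut the first $2n$ steps into blocks of length $r$, and denote by $z_i$
the position at the beginning of the $i$-th block. For a suitable constant $L$ this block
changes only lamps within distance $Lr$ of $z_i$. Call a block $i\leq n/r$ {\it crowded} if
$|z_i-z_j|\leq 2Lr$ for some $n/r<j\leq 2n/r$. The mean number of crowded blocks is at most
$$
C\sum_{k=1}^{2n/r}k\,r^3(kr)^{-3/2}\leq Cr\sqrt n\,.
$$
The element $Y_n$ is determined by $Y_{2n}$, the points $z_i$, and the steps in the crowded
blocks. Indeed, its position is $z_{n/r+1}$. A lamp farther than $Lr$ from all $z_j$ with
$j>n/r$ has the same state at times $n$ and $2n$. Any other lamp can be changed before time
$n$ only by crowded blocks. It follows that
$$
2H_n-H_{2n}\leq C\,\frac nr\log(2r)+Cr^2\sqrt n\leq Cn^{6/7}\,.
$$
We divide by $2n$ and sum over $n=b,2b,4b,\ldots$. For every power $b$ of $2$ we obtain
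$$
H_b\leq hb+Cb^{6/7}\,.
$$

Now let $n\leq 2T$ be arbitrary, and take such $b$ with $b\leq T^{7/9}<2b$. We cut the first $n$
steps into blocks of length $b$ and one shorter block. The probability of a product is at least
the product of the probabilities of its factors. Hence $I_n\leq\Sigma$, where $\Sigma$ is a sum
of independent variables with values in $[0,Cb]$, of which $\lfloor n/b\rfloor$ have the law of
$I_b$ and one corresponds to the short block. Since $\E I_n\geq hn$,
$$
\E|I_n-hn|\leq 2\,\E(\Sigma-hn)_+\leq C\big(Tb^{-1/7}+b+\sqrt{Tb}\big)\leq CT^{8/9}\,.
$$
\qed

\section{Sufficiency of nonamenability}\label{s:suf}

Condition {\rm (H)} plays no role in this section. We use the second moment method in
space-time, as in the hunter and rabbit problem \cite{BPP}.

\begin{lemma}\label{l:upper}
For every $G$ and $\mu$ we have $W_N\leq C\log N$, $N\geq 2$. If $G$ is not amenable, then
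$\sup_NW_N<\infty$.
\end{lemma}
\proof
Let $0\leq f\in\ell^1(G)$. We split the finite set $E=\{M_Nf>1\}$ into disjoint sets
$E_0,\ldots,E_N$ so that $P^nf>1$ on $E_n$. Let $Z_k$ be the random walk on $G$ with step law
$\mu$, started from the counting measure, and let $\mathbb M$ be the resulting measure on paths.
Put $V=\sum_{n=0}^N\ind{E_n}(Z_{N-n})$. For each starting point $P^{N-k}f(Z_k)$,
$0\leq k\leq N$, is a nonnegative martingale. Doob's inequality gives
$\mathbb M(V>0)\leq\|P^Nf\|_1=\|f\|_1$. Also $\mathbb M(V)=|E|$, so by the Cauchy--Schwarz
inequality
\begin{equation}\label{e:second}
|E|^2\leq\|f\|_1\,\mathbb M(V^2)=\|f\|_1\sum_{k,n=0}^N
\big\langle\ind{E_k},P^{|n-k|}\ind{E_n}\big\rangle\,.
\end{equation}
If the norm of $P$ on $\ell^2(G)$ is $\varrho<1$, then the sum in (\ref{e:second}) does not
exceed $\sum\varrho^{|n-k|}(|E_k||E_n|)^{1/2}\leq 2|E|/(1-\varrho)$. This proves the second
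assertion.

In general, the dual form of Stein's inequality says that
$$
\Big\|\sum_{k\in D}P^{n_k}\ind{E_k}\Big\|^2\leq C\sum_{k\in D}|E_k|
$$
for every set $D$ of indices and all integers $n_k\geq 0$. For $k<n$ there is a unique dyadic
interval $D$ which has $k$ in its left half and $n$ in its right half. If $d$ is the first
integer of the right half, then
$\langle\ind{E_k},P^{n-k}\ind{E_n}\rangle=\langle P^{d-k}\ind{E_k},P^{n-d}\ind{E_n}\rangle$.
So the pairs assigned to $D$ contribute at most $C\sum_{k\in D}|E_k|$. Each of the
$O(\log N)$ dyadic lengths thus contributes at most $C|E|$, and (\ref{e:second}) yields
$|E|\leq C\log N\,\|f\|_1$.
\qed

\section{Necessity of nonamenability}\label{s:nec}

We again assume {\rm (H)}. All our negative results come from the following statement, whose
proof occupies three lemmas.

\begin{prop}\label{p:main}
For every sufficiently large integer $T$ there are a measure preserving action of $G$ on a
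standard probability space $(X,m)$ and a function $f$ on $X$ such that $0\leq f\leq e^{2hT}$,
$\|f\|_1=1$ and
$$
m\big(R_{2T}f>c\log(1/\delta_T)\big)\geq 1/4\,.
$$
\end{prop}

It is enough to construct an action of $\Z\wr\Gamma$. We let
$$
\varepsilon=\delta_T^{1/2}\,,\qquad w=\lceil\varepsilon T\rceil\,,\qquad
K=\big\lfloor\tfrac1{16}\log_2(1/\delta_T)\big\rfloor\,.
$$
Since $\delta_T\geq T^{-1/2}$, we have
\begin{equation}\label{e:sizes}
w\geq T^{3/4}\,,\qquad 4^K\leq\varepsilon^{-1/4}\leq T^{1/16}\,.
\end{equation}
By Lemma~\ref{l:delta} we may assume that $K\geq 1$ and $4w\leq T$.

Let $J=\{0,1\}^K$ and $\T=\R/\Z$. With $j=(j_1,\ldots,j_K)\in J$ we associate the arc
$\Delta_j\subset\T$ of points whose binary expansion begins with $j$, and the numbers
$$
t_j=\sum_{r=1}^Kj_r4^{-r}\,,\qquad T_j=T+\lfloor t_jT\rfloor\,,\qquad
\rho_j=e^{-h(T_j-2w)}\,.
$$
Here $T\leq T_j\leq 4T/3$. The mass placed over $\Delta_j$ will be released at time $T_j$.
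Until shortly before that time it will be confined to translates of the set
$$
A_j=\{\gamma\in\Gamma:\;\nu^i(\gamma)\geq e^{-h(T_j-3w)}\mbox{ for some }0\leq i\leq T_j\}\,.
$$

Let $\Omega$ be the product space of families $\omega=(\eta_j(x),\xi(x))_{j\in J,\,x\in\Gamma}$ of
independent variables, where $\xi(x)$ is standard normal, and $\eta_j(x)$ equals $1$ with
probability $\rho_j$ and $0$ otherwise. Integration over $\Omega$ is denoted by $\E_\Omega$. The
group $\Gamma$ acts on $\Omega$ by $(\omega\gamma)(x)=\omega(\gamma x)$. We call a site
$x\in\Gamma$ {\it frozen} if
$$
x\in yA_jB\quad\mbox{for some $j\in J$ and $y\in\Gamma$ with }\eta_j(y)=1\,.
$$
Let $a_\omega(x)=0$ if $x$ is frozen and $a_\omega(x)=1$ if it is not. This function does not
depend on $\xi$, and $a_{\omega\gamma}(x)=a_\omega(\gamma x)$. Consequently the formula
$$
(\omega,z)(\ell,\gamma)=\big(\omega\gamma,\;z+\theta\langle a_\omega\ell,\xi\rangle\big)\,,
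\qquad\theta=\frac1{\sigma\sqrt T}\,,
$$
defines a right action of $\Z\wr\Gamma$ on $X=\Omega\times\T$. It preserves the product $m$ of the
probability on $\Omega$ and the Lebesgue measure on $\T$. We define
$$
f_j(\omega,z)=\rho_j^{-1}\eta_j(e)\ind{\Delta_j}(z)\,,\qquad f=\sum_{j\in J}f_j\,.
$$
The arcs $\Delta_j$ partition $\T$, so $\|f\|_1=1$ and $0\leq f\leq e^{2hT}$. Finally, let
$$
F_j(\omega)=\rho_j^{-1}\sum_{\gamma\in\Gamma}\nu^{T_j}(\gamma)\eta_j(\gamma)\,.
$$

\begin{lemma}\label{l:clock}
For $j\in J$, $0\leq i\leq T_j-4w$ and $x\in\Gamma$ we have
$$
\PP(Y_i\notin A_j)\leq C\varepsilon\,,\qquad \E_\Omega(1-a_\omega(x))\leq C\varepsilon\,,\qquad
\E_\Omega|F_j-1|\leq C\varepsilon\,.
$$
\end{lemma}
\proof
By (\ref{e:delta}) and Markov's inequality,
\begin{equation}\label{e:markov}
\PP(|I_n-hn|>hw)\leq\varepsilon/h\,,\quad n\leq 2T\,.
\end{equation}
If $Y_i\notin A_j$, then $I_i>h(T_j-3w)\geq h(i+w)$, which gives the first bound. Next,
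$|A_j|\leq(T_j+1)e^{h(T_j-3w)}$. Hence the probability that $x$ is frozen is at most
$\sum_j\rho_j|A_jB|\leq C2^KTe^{-hw}$, and this is at most $C\varepsilon$ by (\ref{e:sizes}).

For the last bound we write
$F_j-1=\sum_\gamma\nu^{T_j}(\gamma)(\eta_j(\gamma)/\rho_j-1)$. By (\ref{e:markov}) the terms with
$\nu^{T_j}(\gamma)>e^{-h(T_j-w)}$ contribute at most $2\varepsilon/h$ to the $L^1$ norm. The other
terms are independent and centered, and the variance of their sum is at most
$e^{-h(T_j-w)}/\rho_j=e^{-hw}\leq C\varepsilon^2$.
\qed

Let $U_t$ be the semigroup of standard Brownian motion on $\T$. It multiplies the $l$-th Fourier
coefficient by $e^{-2\pi^2l^2t}$. We regard functions on $\T$ as functions on $X$. The next lemma
says that $f_j$ behaves like $\ind{\Delta_j}$ which starts to diffuse only at time $T_j$.

\begin{lemma}\label{l:release}
For $j\in J$ and integers $0\leq k\leq T$,
$$
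\big\|P^{T_j+k}f_j-U_{k/T}\ind{\Delta_j}\big\|_1\leq C\varepsilon^{1/2}\,.
$$
\end{lemma}
\proof
We write $n=T_j+k$, $\varphi=\ind{\Delta_j}$ and $a=a_\omega$. We have
$$
P^nf_j(\omega,z)=\E\big[\rho_j^{-1}\eta_j(Y_n)\,\varphi(z+\theta\langle a\ell_n,\xi\rangle)\big]\,,
$$
and we will compare this function with
$$
v_1=\E\big[\rho_j^{-1}\eta_j(Y_n)\,\varphi(z+\theta\langle\ell_k,\xi\rangle)\big]\,,\qquad
v_2=\E\,\varphi(z+\theta\langle\ell_k,\xi\rangle)\,.
$$
For fixed $\omega$,
\begin{equation}\label{e:cond}
\E\big[\rho_j^{-1}\eta_j(Y_n)\,\big|\,g_1,\ldots,g_k\big]=F_j(\omega Y_k)\,.
\end{equation}
Therefore $\|v_1-v_2\|_1\leq\E_\Omega|F_j-1|\leq C\varepsilon$.

We next estimate $P^nf_j-v_1$. Let $\E^*$ denote the expectation under the probability which has
density $\rho_j^{-1}\eta_j(Y_n)$ with respect to the joint law of $\omega$ and the walk. Under this
probability $\eta_j(Y_n)=1$, the walk has its original law, and the variables $\xi(x)$ are still
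independent, standard normal, and independent of all the rest. Since
$\int_\T|\varphi(z+s)-\varphi(z)|\,dz\leq 2\min(1,|s|)$, integration in $z$ and $\xi$ gives
$$
\|P^nf_j-v_1\|_1\leq 2\,\E^*\min\big(1,\theta\|a\ell_n-\ell_k\|\big)\,.
$$
We have
$$
\|a\ell_n-\ell_k\|\leq\|(1-a)\ell_k\|+\|\ell_{k+4w}-\ell_k\|+\|a(\ell_n-\ell_{k+4w})\|\,,
$$
and we treat the three terms in turn. The first depends only on $\omega$ and $g_1,\ldots,g_k$.
By (\ref{e:cond}) and Lemmas~\ref{l:mask} and \ref{l:clock},
$$
\E^*\min\big(1,\theta\|(1-a)\ell_k\|\big)\leq\E_\Omega|F_j-1|+
\theta\big(\E\,\E_\Omega\|(1-a)\ell_k\|^2\big)^{1/2}\leq C\varepsilon^{1/2}\,.
$$
The second term has the law of $\|\ell_{4w}\|$, so its second moment is at most
$Cw\leq C\varepsilon T$. For the third we read the walk backwards. Let
$$
(\tilde\ell,\tilde Y)=X_n^{-1}X_{k+4w}=g_n^{-1}\cdots g_{k+4w+1}^{-1}\,.
$$
Then $\ell_{k+4w}-\ell_n=Y_n\tilde\ell$, and $\tilde\ell$ has the law of $\ell_{T_j-4w}$ by the
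symmetry of $\mu$. Since $\eta_j(Y_n)=1$, the function $a$ vanishes on $Y_nA_jB$. By
Lemmas~\ref{l:mask} and \ref{l:clock},
$$
\E^*\|a(\ell_n-\ell_{k+4w})\|^2\leq\E\|\tilde\ell\,\ind{\Gamma\setminus A_jB}\|^2
\leq C\varepsilon T\,.
$$
As $\theta^2T=\sigma^{-2}$, we conclude that $\|P^nf_j-v_1\|_1\leq C\varepsilon^{1/2}$.

It remains to compare $v_2$ with $U_t\varphi$, where $t=k/T=\theta^2\sigma^2k$. The $l$-th
Fourier coefficient of $v_2$ in the variable $z$ is $\hat\varphi(l)\chi_l$, where
$\chi_l=\E\exp(2\pi il\theta\langle\ell_k,\xi\rangle)$. Put $s=2\pi^2l^2$. Since $\xi$ is Gaussian,
$$
\E_\Omega\chi_l=\E\,e^{-s\theta^2\|\ell_k\|^2}\,,\qquad
\E_\Omega|\chi_l|^2=\E\,e^{-s\theta^2\|\ell_k-\ell_k'\|^2}\,.
$$
By (\ref{e:delta}) these numbers differ from $e^{-st}$ and $e^{-2st}$, respectively, by at most
$Cs\delta_T$. Hence $\E_\Omega|\chi_l-e^{-st}|^2\leq C\min(1,l^2\delta_T)$. Since
$|\hat\varphi(l)|\leq 1/|l|$, Parseval's identity yields
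$$
\|v_2-U_t\varphi\|_{L^2(m)}^2\leq C\sum_{l\neq 0}\min(l^{-2},\delta_T)\leq C\varepsilon\,.
$$
\qed

The times $T_j$ are obtained from the arcs $\Delta_j$ by reading the binary digits in base four.
This matches the scaling of Brownian motion, and makes each digit $1$ contribute a fixed amount.
For $i\in J$ we let $|i|=i_1+\cdots+i_K$, and we put $c_0=e^{-4}(3\pi)^{-1/2}$.

\begin{lemma}\label{l:digits}
If $T$ is sufficiently large, $i\in J$ and $|n-T_i|\leq T^{3/4}$, then
$$
\int_{\Omega\times\Delta_i}\big(c_0|i|-P^nf\big)_+\,dm\leq C\,2^K\varepsilon^{1/2}\,.
$$
\end{lemma}
\proof
For each $r$ with $i_r=1$ let $J_r$ be the set of $j\in J$ which agree with $i$ in the first $r-1$
digits and have $j_r=0$. The sets $J_r$ are disjoint. If $j\in J_r$, then
$\frac23\leq 4^r(t_i-t_j)\leq\frac43$. By (\ref{e:sizes}) we may assume that
$T^{3/4}+1\leq 4^{-K}T/6$, and then
$$
\tfrac12\,4^{-r}\leq\frac{n-T_j}{T}\leq\tfrac32\,4^{-r}\,.
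$$
Points $z\in\Delta_i$ and $z'\in\Delta_j$ are at distance at most $2^{1-r}$. The kernel of
$U_t$ is bounded below by the Gaussian kernel, so for $t=(n-T_j)/T$ its value at $(z,z')$ is at
least $c_02^r$. The arcs $\Delta_j$, $j\in J_r$, have total length $2^{-r}$. Therefore
$$
\sum_{r:\,i_r=1}\;\sum_{j\in J_r}U_{(n-T_j)/T}\ind{\Delta_j}(z)\geq c_0|i|\,,\quad z\in\Delta_i\,.
$$
The sum has at most $2^K$ terms. We apply Lemma~\ref{l:release} to each of them and recall that
all $f_j$ are nonnegative.
\qed

\noindent{\it Proof of Proposition~\ref{p:main}}.
Let $i\in J$ and $\pi_n=e^{-T_i}T_i^n/n!$. Let $\sum'$ denote summation over
$|n-T_i|\leq T^{3/4}$. For large $T$ Chebyshev's inequality gives $\sum'\pi_n\geq 1/2$, hence
$$
\big(\tfrac12c_0|i|-Q_{T_i}f\big)_+\leq{\sum}'\pi_n\big(c_0|i|-P^nf\big)_+\,.
$$
By Lemma~\ref{l:digits} and (\ref{e:sizes}),
$$
\sum_{i\in J}\int_{\Omega\times\Delta_i}\big(\tfrac12c_0|i|-R_{2T}f\big)_+\,dm\leq
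C\,4^K\varepsilon^{1/2}\leq C\varepsilon^{1/4}\,.
$$
The union of the sets $\Omega\times\Delta_i$ with $|i|\geq K/2$ has measure at least $1/2$. On the
part of this union where $R_{2T}f\leq c_0K/8$ the integrand is at least $c_0/8$. This part has
measure at most $C\varepsilon^{1/4}$, which is less than $1/4$ for large $T$. Finally,
$K\geq c\log(1/\delta_T)$.
\qed

\noindent{\it Proof of Theorem~\ref{t:weak}}.
Lemma~\ref{l:upper} shows that (iii) implies (i), and (i) implies (ii) by (\ref{e:R}). If $G$ is
amenable, then by Proposition~\ref{p:main} and Lemma~\ref{l:transfer} the weak type constant of
$R_{2T}$ on $G$ is at least $c\log(1/\delta_T)$. This tends to infinity by Lemma~\ref{l:delta},
and (\ref{e:R}) shows that (ii) fails.
\qed

\noindent{\it Proof of Theorem~\ref{t:log}}.
The upper bound is in Lemma~\ref{l:upper}. The preceding proof, (\ref{e:R}) and
Lemma~\ref{l:delta} give $W_{4T}\geq c\log(1/\delta_T)\geq c\log T$ for all large $T$. Since $W_N$
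is nondecreasing and at least $1$, the lower bound follows.
\qed

\noindent{\it Proof of Theorem~\ref{t:div}}.
For $0\leq f\in L^1$ each $P^nf$ is finite a.e., so (\ref{e:div}) means that $Mf=\infty$ a.e.

Consider a free action and suppose that $Mf<\infty$ a.e.\ for every $f\in L^1$. Then
(\ref{e:nik}) holds. Let $\psi\geq 0$ be a finitely supported function on $G$, and let
$E=\{M_N\psi>1\}$. Since $m(X_0)\geq 3/4$, the set of $x\in X$ such that $xg\in X_0$ for at least
half of the elements $g\in E$ has positive measure. By freeness it contains a set $D$ of positive
measure whose translates $Dg$, $g\in E\cup\supp\psi$, are disjoint. Let
$f=\sum_g\psi(g)\ind{Dg}$. For $x\in D$ and all $g\in G$ we have $f(xg)\geq\psi(g)$, and so
$Mf(xg)\geq M_N\psi(g)$. Thus
$$
\tfrac12|E|\,m(D)\leq m(X_0\cap\{Mf>1\})\leq C_0\|\psi\|_1\,m(D)\,.
$$
By monotone convergence $W_N\leq 2C_0$ for every $N$, contrary to Theorem~\ref{t:weak}.

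So $m(Mf=\infty)>0$ for some $0\leq f\in L^1$. By adding small multiples of countably many
functions we find $f$ for which this measure is maximal. The set $\{Mf=\infty\}$ is invariant,
because $P^{n+1}f(x)\geq\mu(g)P^nf(xg)$. If its complement had positive measure, we could apply
the above argument to the complement and enlarge the set. This proves (\ref{e:div}).

Now let $\Gamma=\Z_2\wr\Z^3$. For $k\geq 1$ we choose $T=T(k)$ so large that
Proposition~\ref{p:main} applies and $\Phi(e^{2hT})\leq 2^{-k}\log T$. Let $f^{(k)}$ be the
resulting function and let $b_k=k/\log T(k)\leq k2^{-k}$. We let $G$ act diagonally on the product
of the corresponding spaces and we put $f=\sup_kb_kf^{(k)}$. The supremum is attained a.e., because
$\sum b_k<\infty$. Hence
$$
\int f\Phi(f)\,dm\leq\sum_kb_k\Phi(e^{2hT(k)})\leq\sum_kk2^{-k}<\infty\,.
$$
By Proposition~\ref{p:main} and Lemma~\ref{l:delta}, the independent events
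$\{b_kMf^{(k)}>ck\}$ have measure at least $1/4$. The Borel--Cantelli lemma gives $Mf=\infty$
a.e. Both properties of $f$ persist in almost every ergodic component.
\qed

We close with some comments on the scope of the results. Proposition~\ref{p:main} does not use
amenability. Thus for a nonamenable group satisfying {\rm (H)} the operator $M$ is of weak type
$(1,1)$ on the group, but not uniformly in its probability preserving actions.

The construction needs two noncommuting layers: a walk of positive entropy which measures the
time, and a diffusion whose speed depends on the state of that walk. Finitely supported walks on
abelian groups have zero entropy, so we do not reach metabelian groups. In particular we do not
know whether $\sup_NW_N<\infty$ for $\Z_2\wr\Z^3$ itself. We also do not decide the problem for
finitely presented amenable groups, nor the classical problem for symmetric measures of infinite
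support on $\Z$ (see \cite{BJR,Cu}).

\begin{thebibliography}{99}

\bibitem{BPP} Y. Babichenko, Y. Peres, R. Peretz, P. Sousi, P. Winkler, {\it Hunter, Cauchy
rabbit, and optimal Kakeya sets}, Trans. Amer. Math. Soc. 366 (2014), 5567--5586.

\bibitem{BC} A. Bellow, A. P. Calder\'on, {\it A weak-type inequality for convolution products},
in: Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999, 41--48.

\bibitem{BJR} A. Bellow, R. Jones, J. Rosenblatt, {\it Almost everywhere convergence of
convolution powers}, Ergodic Theory Dynam. Systems 14 (1994), 415--432.

\bibitem{Ca} A. P. Calder\'on, {\it Ergodic theory and translation-invariant operators}, Proc.
Nat. Acad. Sci. U.S.A. 59 (1968), 349--353.

\bibitem{CL} G. Cohen, M. Lin, {\it Doeblin's condition, $\rho$-mixing and spectra of convolution
operators on the circle}, arXiv:2601.17738.

\bibitem{CGGM} M. Cowling, G. Gaudry, S. Giulini, G. Mauceri, {\it Weak type $(1,1)$ estimates for
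heat kernel maximal functions on Lie groups}, Trans. Amer. Math. Soc. 323 (1991), 637--649.

\bibitem{Cu} C. Cuny, {\it On the Ritt property and weak type maximal inequalities for convolution
powers on $\ell^1(\Z)$}, arXiv:1601.05618.

\bibitem{De} Y. Derriennic, {\it Quelques applications du th\'eor\`eme ergodique sous-additif},
Ast\'erisque 74 (1980), 183--201.

\bibitem{EO} A. Erschler, N. Ozawa, {\it Finite-dimensional representations constructed from random
walks}, Comment. Math. Helv. 93 (2018), 555--586.

\bibitem{FS} J. Frisch, E. Silva, {\it The Poisson boundary of wreath products}, preprint (2023).

\bibitem{GR} J. Garc\'ia-Cuerva, J. L. Rubio de Francia, {\it Weighted Norm Inequalities and Related
Topics}, North-Holland, Amsterdam, 1985.

\bibitem{HS} W. Hebisch, L. Saloff-Coste, {\it Gaussian estimates for Markov chains and random walks
on groups}, Ann. Probab. 21 (1993), 673--709.

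\bibitem{JRT} R. Jones, J. Rosenblatt, A. Tempelman, {\it Ergodic theorems for convolutions of a
measure on a group}, Illinois J. Math. 38 (1994), 521--553.

\bibitem{KV} V. A. Kaimanovich, A. M. Vershik, {\it Random walks on discrete groups: boundary and
entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{Ke} H. Kesten, {\it Full Banach mean values on countable groups}, Math. Scand. 7 (1959),
146--156.

\bibitem{Li} E. Lindenstrauss, {\it Pointwise theorems for amenable groups}, Invent. Math. 146
(2001), 259--295.

\bibitem{Ne} A. Nevo, {\it Pointwise ergodic theorems for actions of groups}, in: Handbook of
Dynamical Systems, Vol. 1B, Elsevier, 2006; arXiv:math/0601222.

\bibitem{Or} D. Ornstein, {\it On the pointwise behavior of iterates of a self-adjoint operator},
J. Math. Mech. 18 (1968), 473--477.

\bibitem{Os} V. I. Oseledets, {\it Markov chains, skew products and ergodic theorems for ``general''
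dynamic systems}, Theory Probab. Appl. 10 (1965), 499--504.

\bibitem{Ro} G.-C. Rota, {\it An ``Alternierende Verfahren'' for general positive operators}, Bull.
Amer. Math. Soc. 68 (1962), 95--102.

\bibitem{SS} D. Spector, C. B. Stockdale, {\it The weak-type $(1,1)$ bound for the Hardy--Littlewood
maximal function is $O(\sqrt n\log n)$}, arXiv:2609.05377.

\bibitem{Sp} F. Spitzer, {\it Principles of Random Walk}, 2nd ed., Springer, New York, 1976.

\bibitem{St} E. M. Stein, {\it On the maximal ergodic theorem}, Proc. Nat. Acad. Sci. U.S.A. 47
(1961), 1894--1897.

\bibitem{Ta} T. Tao, {\it Failure of the $L^1$ pointwise and maximal ergodic theorems for the free
group}, Forum Math. Sigma 3 (2015), e27.

\bibitem{WYZ} Z. Wang, J. Yu, F. Zhang, X. Zhang, S. Zhao, {\it The Lebesgue differentiation theorem
in infinite dimensions}, arXiv:2612.15441.

\end{thebibliography}
\end{document}
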